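\documentclass[11pt,a4paper,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.9cm]{geometry}
\usepackage{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\eps}{\varepsilon}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fk}{\mathfrak{k}}
\newcommand{\sfs}{\mathsf{s}}
\newcommand{\tn}[1]{|\!|\!|#1|\!|\!|}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Cor}{Cor}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\tr}{tr}

\title{The area law for gapped Kac spin systems in every dimension}
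\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study quantum spins on a $d$-dimensional lattice with arbitrary pair interactions of Kac type, that is, of long but finite range and bounded total strength. We prove that a unique gapped ground state obeys the entanglement area law, uniformly in the volume, once the range exceeds a constant that depends only on the gap, on $d$ and on the dimension of a spin. The ground state is moreover short-range entangled. Both statements carry over to nearest-neighbor magnets of large spin. The main ingredient is a theorem about states: if an exponentially clustering pure state nearly satisfies a family of commuting local constraints, then a quasi-local unitary makes all of them exact. In particular, clustering implies the area law near product states and near the toric code.
\end{abstract}
\maketitle

\section{Introduction}

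Let $\Lambda$ be a finite box in $\mathbb Z^d$ or a $d$-dimensional discrete torus, with the $\ell^\infty$-distance $|x-y|$ and closed balls $B_r(x)$. Each $x\in\Lambda$ carries a nonempty \emph{cell} $I_x$ of at most $N$ spins, each with Hilbert space $\mathbb C^q$. We write $x_i$ for the position of the cell of spin $i$ and study the Hamiltonians
\begin{equation}\label{def:H}
H=\sum_i h_i+\frac1N\sum_{i<j:\ |x_i-x_j|\le1}h_{ij},\qquad \|h_i\|\le1,\quad\|h_{ij}\|\le1,
\end{equation}
where $h_i$ and $h_{ij}$ are arbitrary self-adjoint operators on the indicated spins. The main example is a Kac model, with one spin per site of a box and pair interactions of range $R$ and norm at most $R^{-d}$. Cutting the box into cubes of side $R$ gives \eqref{def:H} with $N=R^d$.

Our only spectral assumption is that $H$ has a unique ground state $\psi$, of energy $E$, with a gap:
\begin{equation}\label{eq:gap}
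H-E\ge\gamma\,(1-|\psi\rangle\langle\psi|),\qquad\gamma>0 .
\end{equation}

\subsection{The area law}
For a unit vector $\eta$ and a set $A$ of spins, let $S_\eta(A)$ be the von Neumann entropy of the marginal of $\eta$ on $A$. The boundary $\partial A\subset\Lambda$ consists of all $x$ such that the cells in $B_1(x)$ contain both a spin in $A$ and a spin outside $A$. A subset of $\Lambda$ is identified with the union of its cells.

The area law conjecture states that $S_\psi(A)\le C|\partial A|$, with $C$ independent of the volume, for every unique gapped ground state of a bounded finite-range interaction. It was proved for $d=1$ by Hastings \cite{H07}, and a proof for $d=2$ appears in the recent preprint \cite{OAI}. For $d\ge3$ it is open. We prove it in all dimensions for the class \eqref{def:H} with $N$ large and fixed.

\subsection{Results}
We call a unitary \emph{quasi-local}, with parameters $C,c,\beta>0$, if it is the time-one propagator of a Hamiltonian $\sum_{x\in\Lambda}\sum_{r\in\mathbb N}\Phi_{x,r}(t)$ such that $\Phi_{x,r}(t)$ is supported in $B_r(x)$ and $\|\Phi_{x,r}(t)\|\le Ce^{-cr^\beta}$. The image of a product vector under such a unitary is called short-range entangled.

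\begin{theorem}\label{thm:kac}
For all $d\ge1$, $q\ge2$ and $\gamma>0$ there is $N_0$ with the following property. Let $N\ge N_0$, let $\Lambda$ be arbitrary, and let $H$ be given by \eqref{def:H} and satisfy \eqref{eq:gap}.
\begin{enumerate}
\item[(i)] With an exponent $p$ that depends only on $d$, every set $A$ of spins satisfies
\begin{equation}\label{eq:arealaw}
S_\psi(A)\le(\log N)^{p}\,|\partial A| .
\end{equation}
\item[(ii)] The ground state is the image of a product vector under a quasi-local unitary whose parameters depend only on $d,q,\gamma$ and $N$.
\end{enumerate}
\end{theorem}

The total interaction of a spin is of order one and may be disordered and frustrated. We assume nothing about the minimizers of the mean-field energy, about gaps of subsystems, or about gapped paths starting at $H$. The condition $N\ge N_0(d,q,\gamma)$ is essential for our proof, and we do not settle the conjecture for general interactions.

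\subsubsection*{Gapped lattice systems}
To our knowledge, the area law in (i) is new for $d\ge3$, and (ii) is new for $d\ge2$. For chains, short-range entanglement was proved in \cite{DFC}. The two-dimensional result \cite{OAI} was preceded by \cite{AAG} on locally gapped frustration-free systems. In arbitrary dimension, area laws are known for instance for harmonic lattices \cite{PEDC} and for the subcritical transverse-field Ising model \cite{AW}, and they are stable along gapped paths \cite{VMV,MAVV}.

\subsubsection*{Mean-field systems}
Kim and Kuwahara \cite{KK} proved the bound $C\log N$ for gapped fully connected systems, which corresponds to a single cell in \eqref{def:H}. They treat Kac-normalized non-summable power laws in \cite{KK2}. In both works the interaction range grows with the system, so that each spin becomes pure in the thermodynamic limit. At fixed range this is no longer the case, and adding up one-spin entropies as in \cite{KK} gives only $C|\Lambda|\log N$.

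\subsubsection*{Large spins}
Theorem \ref{thm:kac} also has a consequence for short-range models. Let $\mathbf S_x$ be the vector of spin operators of spin $\sfs\in\frac12\mathbb N$ at $x$.

\begin{corollary}\label{cor:spin}
For all $d$ and $\gamma$ there is $\sfs_0$ such that the following holds for $\sfs\ge\sfs_0$. If
\begin{equation}\label{def:Hs}
H=\sum_x\mathbf h_x\cdot\mathbf S_x+\frac1\sfs\sum_{\{x,y\}:\ |x-y|=1}\mathbf S_x\cdot\mathsf J_{xy}\mathbf S_y,\qquad|\mathbf h_x|\le1,\quad\|\mathsf J_{xy}\|\le1,
\end{equation}
with real coefficients, satisfies \eqref{eq:gap}, then $S_\psi(A)\le(\log2\sfs)^p|\partial A|$ for all $A\subset\Lambda$. If each spin is realized as the symmetric subspace of $2\sfs$ qubits, then Theorem \ref{thm:kac}(ii) holds as well.
\end{corollary}

\subsubsection*{Clustering states}
Theorem \ref{thm:kac} rests on a second result, which involves no Hamiltonian. Let each $x\in\Lambda$ carry a Hilbert space of dimension at most $D$. For a unit vector $\eta$ and disjoint $X,Y\subset\Lambda$ let
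\[
\Cor_\eta(X,Y)=\sup\big|\langle OO'\rangle_\eta-\langle O\rangle_\eta\langle O'\rangle_\eta\big|,
\]
where $O$ and $O'$ have norm at most one and are supported in $X$ and $Y$. For $\xi\ge1$ we say that $\eta$ is \emph{$\xi$-clustering} if
\begin{equation}\label{def:clust}
\Cor_\eta(X,Y)\le|X|\,e^{-\dist(X,Y)/\xi}\qquad\text{whenever }\dist(X,Y)\ge\xi .
\end{equation}

\begin{theorem}\label{thm:state}
There are $c_0,C_0>0$, depending only on $d$, with the following property. Let $\eta$ be $\xi$-clustering, let $0<\eps\le c_0\xi^{-8d}$, and let $(Q_x)_{x\in\Lambda}$ be commuting orthogonal projections, with $Q_x$ supported in $B_1(x)$ and $\|Q_x\eta\|\le\eps$. Then there is a quasi-local unitary $U$, with parameters depending only on $d$ and $\xi$, such that $Q_xU\eta=0$ for all $x$ and
\begin{equation}\label{eq:entdiff}
|S_\eta(A)-S_{U\eta}(A)|\le C_0\sqrt\eps\,|\partial A|\log D\qquad\text{for all }A\subset\Lambda .
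\end{equation}
In particular, the common kernel $\mathcal C$ of the $Q_x$ is nontrivial and
\begin{equation}\label{eq:code}
S_\eta(A)\le C_0|\partial A|\log D+\log\dim\mathcal C .
\end{equation}
\end{theorem}

Brand\~ao and Horodecki \cite{BH} proved that exponential clustering implies the area law for $d=1$ and asked whether the same is true for $d\ge2$. Theorem \ref{thm:state} gives a positive answer near commuting projector states. For example, a $\xi$-clustering state whose one-site marginals all have an eigenvalue at least $1-c_0^2\xi^{-16d}$ is short-range entangled and obeys the area law. The criterion of \cite{AW} also concerns states alone, but it requires decorrelation of the amplitudes and phases in a product basis. For the toric code, small syndrome probabilities were used in \cite{CMT} to witness topological order up to a finite length. For clustering pure states, Theorem \ref{thm:state} determines the phase on all scales.

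The threshold for $\eps$ must decay at least like a power of $\xi$. On a ring of odd length $L$, the projections onto parallel neighboring Ising spins have no common kernel. The uniform superposition of the configurations with one parallel pair has $\eps=L^{-1/2}$ and is trivially $L$-clustering.

\subsubsection*{Idea of the proof}
The gap forces each spin to be pure up to an error $O(N^{-1})$, as found in \cite{KK}. Hence every cell contains $O(1)$ excitations relative to a product state. We show that the gap also makes the Bogoliubov matrix at this product state positive. We interpolate between this matrix and its diagonal part and implement the interpolation on the spins. This gives a unitary after which only $O(N^{-1})$ excitations per cell remain. It is a spin version of the generalized Bogoliubov transformations of \cite{BS}. An interpolation between a mean-field ground state and the vacuum, controlled by Gronwall's inequality, is used for the Bose gas in \cite{R}.

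A small positive density of excitations still allows a volume law. Theorem \ref{thm:state} removes the remaining excitations exactly. If $F$ is a local projection with $\|F\eta\|\le\eps$, then clustering and Uhlmann's theorem give a local anti-Hermitian $G$ of norm $O(\eps)$ with $G\eta=F\eta+O(\eps^2)$. A circuit built from these generators cancels all isolated violations of the constraints at once. Two distant violations have amplitude $O(\eps^2)$, again by clustering. We iterate on geometrically growing scales, which the superexponential decrease of $\eps$ allows. Quadratically convergent schemes on growing scales are familiar from fault tolerance \cite{G} and, for Hamiltonians, from the stability of topological order \cite{BHM}. In one dimension, local unitaries are built from the closeness of distant marginals in \cite{KSY,DFC}.

\subsubsection*{Structure of the paper}
Section \ref{sec:fluc} derives the Bogoliubov approximation from the gap, uniformly in the volume. Section \ref{sec:prel} states the known results that we use and constructs the local generators. Section \ref{sec:proof} proves Theorem \ref{thm:state}, Theorem \ref{thm:kac} and Corollary \ref{cor:spin}, in this order.

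\section{Fluctuations around the mean-field state}\label{sec:fluc}

In this section $H$ satisfies \eqref{def:H} and \eqref{eq:gap}, and $N$ is large. The constants $C,c>0$ depend only on $d,q,\gamma$ and may change from line to line. Expectations and variances without a subscript refer to $\psi$.

\subsection{Number of excitations}
Let $\rho_i$ be the marginal of $\psi$ on spin $i$, and let $\varphi_i$ be a unit eigenvector for its largest eigenvalue. We set
\[
n_i=1-|\varphi_i\rangle\langle\varphi_i|,\qquad\cN_x=\sum_{i\in I_x}n_i,\qquad\Omega=\bigotimes_i\varphi_i .
\]
The operators on spin $i$ decompose as $\mathbb C\oplus\fp_i\oplus\fk_i$. Here $\mathbb C$ stands for the multiples of the identity, $\fk_i=\{O:O=n_iOn_i\}$, and $\fp_i$ consists of the operators that are off-diagonal with respect to $n_i$. The space $\fa_i=\fp_i\oplus\fk_i$ consists of all operators with zero expectation in $\varphi_i$. Note that $[\fk_i,\fp_i]\subset\fp_i$ and $[n_i,\fa_i]\subset\fp_i$. Since $\rho_i$ commutes with $n_i$,
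\begin{equation}\label{eq:centered}
\langle O\rangle=0\qquad\text{for }O\in\fp_i .
\end{equation}
By a \emph{pair operator} we mean a sum
\[
K=\sum_{i<j}K_{ij},\qquad K_{ij}\in\fa_i\otimes\fa_j,\qquad\|K_{ij}\|\le CN^{-1}e^{-c|x_i-x_j|} .
\]
The estimates \eqref{eq:cond} below are the analogues for \eqref{def:H} of results in \cite{KK}.

\begin{proposition}\label{prop:cond}
For self-adjoint operators $O_i$ on the spins $i$ we have
\begin{equation}\label{eq:cond}
\Var\Big(\sum_iO_i\Big)\le C\sum_i\|O_i\|^2,\qquad\text{and moreover}\qquad\langle n_i\rangle\le\frac CN .
\end{equation}
Up to an additive constant, $H$ is a sum of self-adjoint terms
\begin{equation}\label{eq:normal}
H=\sum_i(\omega_i+\lambda_i)+K_H,
\end{equation}
where $\omega_i\in\fk_i$ with $\|\omega_i\|\le C$, $\lambda_i\in\fp_i$ with $\|\lambda_i\|\le CN^{-1/2}$, and $K_H$ is a pair operator with no terms for $|x_i-x_j|>1$.
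\end{proposition}

\begin{proof}
For self-adjoint $O$, the gap gives
\begin{equation}\label{eq:poincare}
\gamma\Var(O)\le\tfrac12\langle[O,[H,O]]\rangle,\qquad\gamma^2\Var(O)\le\|[H,O]\psi\|^2 .
\end{equation}
Each spin interacts with at most $3^dN$ others. For $O=\sum_iO_i$, the double commutator is therefore a sum of one- and two-spin terms whose norms add up to at most $C\sum_i\|O_i\|^2$. This proves the variance bound.

Write the terms of $H$ that involve spin $i$ as $\sum_\sigma\sigma F_\sigma$, where $\sigma$ runs through an orthonormal basis of the Hermitian matrices on that spin. Each $F_\sigma$ is a constant plus at most $3^dN$ one-spin terms of norm at most $C/N$, so $\Var(F_\sigma)\le C/N$. With $\bar h_i=\sum_\sigma\langle F_\sigma\rangle\sigma$, every operator $O$ on spin $i$ thus satisfies
\begin{equation}\label{eq:mf}
\big\|\big([H,O]-[\bar h_i,O]\big)\psi\big\|\le CN^{-1/2}\|O\| .
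\end{equation}
Choose a rank-one projection $\pi$ onto an eigenvector of $\bar h_i$ such that $\langle\pi\rangle\ge1/q$. By \eqref{eq:poincare} and \eqref{eq:mf}, $\langle\pi\rangle(1-\langle\pi\rangle)\le C/N$. Hence $\langle n_i\rangle\le1-\langle\pi\rangle\le C/N$.

Decomposing each $h_{ij}$ according to $(\mathbb C\oplus\fa_i)\otimes(\mathbb C\oplus\fa_j)$ gives \eqref{eq:normal}. Up to a constant, $\omega_i+\lambda_i$ equals $\tilde h_i=h_i+N^{-1}\sum_j\langle\varphi_j,h_{ij}\varphi_j\rangle$. Since $\|\rho_j-|\varphi_j\rangle\langle\varphi_j|\|_1=2\langle n_j\rangle\le C/N$, we have $\|\tilde h_i-\bar h_i\|\le C/N$. Since $\langle[H,O]\rangle=0$, \eqref{eq:mf} gives $\|[\bar h_i,\rho_i]\|\le CN^{-1/2}$. Therefore $\|\lambda_i\|=\|[\tilde h_i,n_i]\|\le CN^{-1/2}$.
\end{proof}

We measure the number of excitations in a vector $\eta$ by
\[
\cM(\eta)=\max_x\|(\cN_x+1)\eta\| .
\]

\begin{lemma}\label{lem:bounds}
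Fix $x\in\Lambda$ and a vector $\eta$.
\begin{enumerate}
\item[(a)] Let $F=\sum_jF_j$ with $F_j\in\fa_j$ and $\|F_j\|\le CN^{-1}e^{-c|x_j-x|}$. Then
\[
\|F\eta\|^2\le\frac CN\sum_ye^{-c|x-y|}\langle\eta,(\cN_y+1)\eta\rangle .
\]
If $F_j\in\fk_j$ for all $j$, then $\|F\eta\|\le CN^{-1}\cM(\eta)$.
\item[(b)] Let $K$ be a pair operator with $\|K_{ij}\|\le CN^{-1}e^{-c|x_i-x|-c|x_j-x|}$. Then
\[
|\langle\eta,K\eta\rangle|\le C\max_y\langle\eta,(\cN_y+1)\eta\rangle,\qquad\|K\eta\|\le C\cM(\eta) .
\]
\end{enumerate}
\end{lemma}

\begin{proof}
The exponential weights are summable. It thus suffices to consider terms of norm at most $1/N$ inside a union of two cells. Let $\cN$ be the number of excitations in this union.

(a) If all $F_j\in\fk_j$, then $F$ commutes with the $n_j$ and $\|F\eta\|\le N^{-1}\|\cN\eta\|$. Since $\cN\le2N$, this is also at most $CN^{-1/2}\|\cN^{1/2}\eta\|$. If $F_j=(1-n_j)F_jn_j$, then $\|F\eta\|\le N^{-1}\sum_j\|n_j\eta\|\le CN^{-1/2}\|\cN^{1/2}\eta\|$. Such an $F$ lowers $\cN$ by one. Taking adjoints between eigenspaces of $\cN$ gives $\|F^*\eta\|\le CN^{-1/2}\|(\cN+1)^{1/2}\eta\|$. A general $F$ is a sum of these three types.

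(b) Expand the first factor of $K_{ij}$ in matrix units $e$ of a basis containing $\varphi_i$. This gives $K=\sum_i\sum_ee\,F_{i,e}$, where $F_{i,e}$ is as in (a) and does not act on spin $i$. Every $e$ that occurs satisfies $e=n_ie$ or $e=en_i$. Accordingly, $|\langle\eta',eF_{i,e}\eta\rangle|$ is at most $\|n_i\eta'\|\|F_{i,e}\eta\|$ or $\|F_{i,e}^*\eta'\|\|n_i\eta\|$. Summing over $i$ with the Cauchy--Schwarz inequality, we find
\[
|\langle\eta',K\eta\rangle|\le C\|(\cN+1)^{1/2}\eta'\|\,\|(\cN+1)^{1/2}\eta\| .
\]
As $K$ changes $\cN$ by at most two, this also implies $\|K\eta\|\le C\|(\cN+1)\eta\|$.
\end{proof}

\begin{lemma}\label{lem:moments}
Let $(K_s)_{s\in[0,1]}$ be a continuous family of self-adjoint pair operators, with constants uniform in $s$. Let $\ii\partial_sW_s=K_sW_s$ and $W_0=1$. Then $\cM(W_s\psi)\le C$ for all $s\in[0,1]$.
\end{lemma}

\begin{proof}
By \eqref{eq:normal}, $[\cN_x,[H,\cN_x]]$ is the sum of $-\sum_{i\in I_x}\lambda_i$ and an operator as in Lemma \ref{lem:bounds}(b). Its expectation is bounded, by \eqref{eq:centered} and $\langle\cN_y\rangle\le C$. Hence \eqref{eq:poincare} gives $\Var(\cN_x)\le C$, and so $\cM(\psi)\le C$. Lemma \ref{lem:bounds}(b) also applies to $[K_s,\cN_x]$, so that
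\[
\big|\partial_s\|(\cN_x+1)W_s\psi\|^2\big|\le2\|(\cN_x+1)W_s\psi\|\,\|[K_s,\cN_x]W_s\psi\|\le C\cM(W_s\psi)^2 .
\]
We integrate, maximize over $x$ and apply Gronwall's inequality.
\end{proof}

\subsection{Bogoliubov matrix}
Complete $\varphi_i$ to an orthonormal eigenbasis of $\omega_i$ by vectors $\varphi_{i\alpha}$ with eigenvalues $\omega_{i\alpha}$, $1\le\alpha\le q-1$. We define
\[
b_{i\alpha}=|\varphi_i\rangle\langle\varphi_{i\alpha}|,\qquad\tau_{i\alpha+}=\frac{b_{i\alpha}+b_{i\alpha}^*}{\sqrt2},\qquad\tau_{i\alpha-}=\frac{b_{i\alpha}-b_{i\alpha}^*}{\ii\sqrt2},
\]
and regard $\tau=(\tau_\mu)$ as a column of operators. An index $\mu=(i,\alpha,\pm)$ belongs to the spin $i$ and to the cell at $x_\mu=x_i$. Let $J$ be the matrix whose only nonzero entries are $J_{i\alpha+,i\alpha-}=-J_{i\alpha-,i\alpha+}=1$. For $\mu,\nu$ belonging to spin $i$,
\begin{equation}\label{eq:ccr}
[\tau_\mu,\tau_\nu]\in\ii J_{\mu\nu}+\fk_i .
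\end{equation}
The projection $\Pi=(1+\ii J)/2$ selects the lowering operators:
\begin{equation}\label{eq:Pi}
(\Pi\tau)_{i\alpha+}=b_{i\alpha}/\sqrt2,\qquad(\Pi\tau)_{i\alpha-}=-\ii b_{i\alpha}/\sqrt2 .
\end{equation}
For a column $u=(u_\mu)$ of vectors in the Hilbert space we set $\tn u^2=\max_x\sum_{\mu:\,x_\mu=x}\|u_\mu\|^2$. Then
\begin{equation}\label{eq:count}
\tn{\Pi\tau\eta}^2=\max_x\langle\eta,\cN_x\eta\rangle .
\end{equation}

We write $T\in\cK$ if $T$ is a matrix with $|T_{\mu\nu}|\le CN^{-1}e^{-c|x_\mu-x_\nu|}$. We call a matrix \emph{on-site} if it has norm at most $C$ and does not couple different spins. Up to a change of constants, $\cK$ is closed under sums, products and multiplication by on-site matrices. The block of $T\in\cK$ between the cells $x$ and $y$ has norm at most $Ce^{-c|x-y|}$. Hence matrices of both kinds are bounded with respect to $\tn\cdot$.

For a pair operator $K$, let $\Gamma(K)\in\cK$ be the symmetric matrix such that the $\fp_i\otimes\fp_j$-component of $K_{ij}$ is $\sum\Gamma(K)_{\mu\nu}\tau_\mu\tau_\nu$, the sum running over $\mu$ belonging to $i$ and $\nu$ belonging to $j$. Entries within one spin are set to zero.

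\begin{lemma}\label{lem:comm}
For a pair operator $K$ we have, componentwise,
\[
[K,\tau]=-\ii J\Gamma(K)\tau+\cR,\qquad\cR_\mu=\sum_{j\ne i}(r_{\mu j}+r'_{\mu j}) .
\]
Here $i$ is the spin of $\mu$, and $r_{\mu j}\in\fa_i\otimes\fa_j$ and $r'_{\mu j}\in\fk_j$ have norms at most $CN^{-1}e^{-c|x_i-x_j|}$. If $P$ is a matrix with $P-\Pi\in\cK$, then
\begin{equation}\label{eq:rem}
\tn{P\cR\eta}\le CN^{-1/2}\cM(\eta) .
\end{equation}
\end{lemma}

\begin{proof}
The commutator $[K_{ij},\tau_\mu]$ lies in $(\mathbb C\oplus\fa_i)\otimes\fa_j$. We let $r_{\mu j}$ and $r'_{\mu j}$ be its components in $\fa_i\otimes\fa_j$ and $\mathbb C\otimes\fk_j$. By \eqref{eq:ccr} and $[\fk_i,\fp_i]\subset\fp_i$, the components in $\mathbb C\otimes\fp_j$ add up to $(-\ii J\Gamma(K)\tau)_\mu$.

We first prove \eqref{eq:rem} for $P=\Pi$. By \eqref{eq:Pi}, $(\Pi\cR)_\mu$ is a multiple of the remainder in $[K,b_{i\alpha}]$. For any operator $O$ on spin $i$, the vector $[O,b_{i\alpha}]\varphi_i$ is a multiple of $\varphi_i$. So the $\fa_i$-component of $[O,b_{i\alpha}]$ annihilates $\varphi_i$, and the $r$-part of $(\Pi\cR)_\mu$ carries a factor $n_i$ on the right. We expand it in matrix units on spin $i$ and apply Lemma \ref{lem:bounds}(a) to $n_i\eta$. The squared norms, summed over the cell $x$, are at most
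\[
\frac CN\sum_ye^{-c|x-y|}\langle\eta,\cN_x(\cN_y+1)\eta\rangle\le\frac CN\cM(\eta)^2 .
\]
The $r'$-part contributes at most $CN^{-1}\cM(\eta)$ to each component, by the last claim of Lemma \ref{lem:bounds}(a). This suffices, since a cell has at most $2qN$ components.

Now let $T\in\cK$. The $r$-part of $N(T\cR)_\mu$ satisfies the hypothesis of Lemma \ref{lem:bounds}(b) at $x=x_\mu$. The $r'$-part of $(T\cR)_\mu$ satisfies that of the last claim in (a). Hence $\|(T\cR)_\mu\eta\|\le CN^{-1}\cM(\eta)$, which again suffices.
\end{proof}

Let $\omega$ be the diagonal matrix with entry $\omega_{i\alpha}$ at both indices $(i,\alpha,\pm)$. It commutes with $J$. The Bogoliubov matrix is the real symmetric matrix $M=\omega+\Gamma(K_H)$. From \eqref{eq:normal}, \eqref{eq:ccr} and Lemma \ref{lem:comm} we obtain
\begin{equation}\label{eq:eom}
[H,\tau]=-\ii JM\tau+\cR+\zeta+\text{scalars},
\end{equation}
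where $\zeta_\mu\in\fk_i$ comes from $[\lambda_i,\tau_\mu]$ and $\|\zeta_\mu\|\le CN^{-1/2}$. By \eqref{eq:cond}, $\tn{\zeta\psi}\le CN^{-1/2}$.

\begin{proposition}\label{prop:M}
For large $N$ we have $c\le M\le C$ and $c\le\omega\le C$.
\end{proposition}

\begin{proof}
The upper bounds follow from the Schur test. For a real vector $v\ne0$ let $O_v=\sum_\mu v_\mu\tau_\mu$. The commutators of $O_v$ with elements of $\fa_i\otimes\fa_j$ or $\fk_j$ have zero expectation in $\Omega$. Hence \eqref{eq:eom} and \eqref{eq:ccr} give
\[
\langle[O_v,[H,O_v]]\rangle_\Omega=(Jv)\cdot M(Jv) .
\]
The double commutator consists of one- and two-spin terms of total norm at most $C|v|^2$. By \eqref{eq:cond}, the two-spin marginals of $\psi$ and $\Omega$ differ by at most $CN^{-1/2}$ in trace norm. So \eqref{eq:poincare} yields
\[
(Jv)\cdot M(Jv)\ge2\gamma\Var(O_v)-CN^{-1/2}|v|^2 .
\]
For $w=J^Tv$, \eqref{eq:ccr} and \eqref{eq:cond} give $|\langle[O_v,O_w]\rangle|\ge(1-C/N)|v|^2$ and $\Var(O_w)\le C|v|^2$. The uncertainty relation then implies $\Var(O_v)\ge c|v|^2$. This proves $M\ge c$ for large $N$. Finally, $\omega$ is the diagonal of $M$.
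\end{proof}

\subsection{Removal of the pair excitations}

\begin{proposition}\label{prop:bog}
There is a family $(K_s)$ as in Lemma \ref{lem:moments} such that $W=W_1$ satisfies
\[
\langle\cN_x\rangle_{W\psi}\le C/N\qquad\text{for all }x\in\Lambda .
\]
\end{proposition}

\begin{proof}
For $s\in[0,1]$ let $M_s=(1-s)M+s\omega$ and $L_s=-\ii JM_s$. By Proposition \ref{prop:M}, $c\le M_s\le C$. The matrix $M_s^{1/2}L_sM_s^{-1/2}$ is Hermitian, with spectrum in $[-C,-c]\cup[c,C]$. Fix a contour $\Xi$ in the open left half plane that encircles $[-C,-c]$. On it, $R_s(z)=(z-L_s)^{-1}$ is uniformly bounded. The spectral projection of $L_s$ for the negative eigenvalues is
\[
P_s=\frac1{2\pi\ii}\oint_\Xi R_s(z)\,dz,\qquad\text{and}\qquad P_1=\Pi .
\]

\emph{Kernel bounds.} We use the Combes--Thomas argument \cite{CT}. The matrix $L_s$ couples only cells at distance at most one. Conjugating it by the diagonal matrix $e^{\delta|x_\mu-y|}$ therefore changes it by $O(\delta)$ in norm. For small fixed $\delta$, a Neumann series shows that the block of $R_s(z)$ between the cells $x$ and $y$ has norm at most $Ce^{-\delta|x-y|}$. With $\Delta=L_s-L_1\in\cK$ we have
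\[
R_s=R_1+R_1\Delta R_1+R_1\Delta R_s\Delta R_1 .
\]
Here $R_1$ is on-site. The rows and columns of $\Delta$ have Euclidean norm at most $CN^{-1/2}$ and are supported in neighboring cells, so $\Delta R_s\Delta\in\cK$. Thus $R_s-R_1\in\cK$, and $\partial_sR_s=R_s\dot L_sR_s\in\cK$. Integrating over $\Xi$, we find
\[
P_s-\Pi\in\cK,\qquad T_s:=[\dot P_s,P_s]\in\cK .
\]
The matrix $T_s$ is Kato's generator \cite{K} and satisfies $\dot P_s=[T_s,P_s]$.

\emph{Definition of $K_s$.} We have $\overline{L_s}=-L_s=JL_s^TJ^{-1}$, and hence $\overline{P_s}=1-P_s=JP_s^TJ^{-1}$. It follows that $T_s$ is real and that $JT_s^TJ^{-1}=-T_s$. So $\Sigma_s=-JT_s\in\cK$ is real and symmetric. We define
\[
K_s=\frac12\sum(\Sigma_s)_{\mu\nu}\tau_\mu\tau_\nu,
\]
where the sum runs over $\mu,\nu$ belonging to different spins. This is a self-adjoint pair operator. The omitted entries of $\Sigma_s$ are $O(N^{-1})$, and there are at most $2q$ of them per row. Lemma \ref{lem:comm} therefore gives
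\begin{equation}\label{eq:flow}
\ii[K_s,\tau]=T_s\tau+\mathcal E_s,\qquad\tn{P_s\mathcal E_s\eta}\le CN^{-1/2}\cM(\eta) .
\end{equation}

\emph{Initial value.} Consider the columns of vectors $u_s=P_s(W_s^*\tau W_s\psi)$. We apply \eqref{eq:eom} to $\psi$, project each component onto $\psi^\perp$, and multiply by $P_0$. The projection removes the scalars and leaves $\tau\psi$ unchanged, by \eqref{eq:centered}. With \eqref{eq:rem} and Lemma \ref{lem:moments} we obtain
\[
(H-E-L_0)u_0=f,\qquad\tn f\le CN^{-1/2} .
\]
Here $H-E\ge0$ acts on each component and $L_0$ acts on the index, so the two commute. Write $H-E-L_0=(H-E-z)+(z-L_0)$. Since $P_0u_0=u_0$ and $\Xi$ encloses no spectrum of $H-E$,
\[
u_0=\frac1{2\pi\ii}\oint_\Xi(H-E-z)^{-1}R_0(z)f\,dz .
\]
Both resolvents are bounded with respect to $\tn\cdot$, so $\tn{u_0}\le CN^{-1/2}$.

\emph{Propagation.} By \eqref{eq:flow} and $\dot P_s+P_sT_s=T_sP_s$,
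\[
\partial_su_s=T_su_s+W_s^*P_s\mathcal E_sW_s\psi .
\]
By Lemma \ref{lem:moments}, the last term has $\tn\cdot$-norm at most $CN^{-1/2}$. Gronwall's inequality gives $\tn{u_1}\le CN^{-1/2}$. Since $P_1=\Pi$, the claim follows from \eqref{eq:count}.
\end{proof}

\section{Preliminaries}\label{sec:prel}

We use three known results. The first consists of the Lieb--Robinson bound and exponential clustering \cite{HK,NS}, in the form of \cite[Theorems 1 and 2]{H10}.

\begin{lemma}\label{lem:LR}
Let $\sum_Z\Phi_Z$ be a Hamiltonian on a finite metric space of spins, and suppose that $\sum_{Z\ni i}\|\Phi_Z\|\,|Z|\,e^{\delta\diam Z}\le\sigma$ for all $i$, where $\delta>0$. Let $O,O'$ have norm at most one and be supported on disjoint sets $X,Y$ of spins. Then the Heisenberg evolution satisfies
\[
\|[O(t),O']\|\le2|X|e^{-\delta\dist(X,Y)}(e^{2\sigma|t|}-1),
\]
also when the Hamiltonian depends on time. In a unique ground state with gap $\gamma$, the connected correlation of $O$ and $O'$ is at most $C|X|e^{-c\dist(X,Y)}$, where $C,c>0$ depend only on $\delta,\sigma,\gamma$.
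\end{lemma}

We apply this with the distance $1+|x_i-x_j|$ between different spins. For $H$ and for pair operators, $\delta$ and $\sigma$ are then independent of $N$. For disjoint $X,Y\subset\Lambda$ we obtain
\begin{align}
\Cor_\psi(X,Y)&\le CN|X|e^{-c\dist(X,Y)},\label{eq:HK}\\
\|[\mathcal W^*O\mathcal W,O']\|&\le CN\min(|X|,|Y|)\,e^{-c\dist(X,Y)},\label{eq:LR}
\end{align}
where $\mathcal W$ is the propagator, between any two times, of a family as in Lemma \ref{lem:moments}.

The second result is small incremental entangling, in integrated form.

\begin{lemma}[\cite{VMV,MAVV}]\label{lem:SIE}
There is a universal constant $C$ such that the following holds. If $G=-G^*$ acts on tensor factors of total dimension $D'$, then $|S_{e^G\eta}(A)-S_\eta(A)|\le C\|G\|\log D'$ for all unit vectors $\eta$ and all $A$.
\end{lemma}

The third combines Uhlmann's theorem with the Powers--St\o rmer inequality.

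\begin{lemma}[\cite{U,PS}]\label{lem:uhl}
Let $u,v\in\mathcal H_1\otimes\mathcal H_2$ be vectors in a finite-dimensional space, with unnormalized marginals $\rho_u,\rho_v$ on $\mathcal H_2$. There is a unitary $V$ on $\mathcal H_1$ with $\|Vu-v\|^2\le\|\rho_u-\rho_v\|_1$.
\end{lemma}

It has the following consequence, in which the small norm of the generator is the important point.

\begin{lemma}\label{lem:gen}
Let $\eta$ be a unit vector and $X\subset Z\subset\Lambda$. Let $F$ be an orthogonal projection supported in $X$. Suppose that $\|F\eta\|\le\eps$ and $\Cor_\eta(X,Z^c)\le\eps^4$. Then there is $G=-G^*$, supported in $Z$, with
\[
\|G\|\le2\eps,\qquad\|G\eta-F\eta\|\le2\eps^2 .
\]
\end{lemma}

\begin{proof}
Put $t=\|F\eta\|$. The marginals of $F\eta$ and $t\eta$ on $Z^c$ differ in trace norm by
\[
\sup_{O'}\big|\langle FO'\rangle_\eta-\langle F\rangle_\eta\langle O'\rangle_\eta\big|\le\eps^4,
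\]
where $O'$ is supported in $Z^c$ and $\|O'\|\le1$. By Lemma \ref{lem:uhl} there is a unitary $V$ on $Z$ with $\|tV\eta-F\eta\|\le\eps^2$. Let $G=t(FV-V^*F)$. Then $G\eta-F\eta=F(tV\eta-F\eta)-tV^*F\eta$ has norm at most $\eps^2+t^2$.
\end{proof}

\section{Proof of the theorems}\label{sec:proof}

Steps 1 and 2 prove Theorem \ref{thm:state}. In these two steps all constants depend only on $d$. Steps 3 and 4 prove Theorem \ref{thm:kac}, and Step 5 proves Corollary \ref{cor:spin}.

\subsection{Step 1}
We construct one circuit that essentially squares the error. Let $m=36^d$. An \emph{$(r,g)$-circuit} is a product of $m$ layers of gates $e^G$, where $G=-G^*$ and $\|G\|\le g$. Each gate comes with a ball of radius $9r$ that contains its support, and the balls of one layer are disjoint. Conjugation by such a circuit enlarges supports by at most $18mr$.

\begin{lemma}\label{lem:step}
There is $C_*\ge17^d$ with the following property. Let $(Q_x)$ be commuting orthogonal projections supported in $B_1(x)$, let $\eta$ be a unit vector, and let $r\ge1$ be an integer. Suppose that, for all $x$,
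\begin{equation}\label{eq:hyp}
\|Q_x\eta\|\le\eps,\qquad\Cor_\eta(X,Y)\le\eps^4\quad\text{if }X\subset B_{7r}(x)\text{ and }\dist(X,Y)>r .
\end{equation}
Then there is an $(r,2(3r)^d\eps)$-circuit $V$ with $\|Q_zV\eta\|\le C_*r^{2d}\eps^2$ for all $z$.
\end{lemma}

\begin{proof}
Fix a total order on $\Lambda$ and define
\[
F_x=Q_x\prod_{y<x,\ |y-x|\le6r}(1-Q_y) .
\]
This projection is supported in $B_{7r}(x)$, and $\|F_x\eta\|\le\eps$. Lemma \ref{lem:gen} with $Z=B_{8r}(x)$ gives $G_x=-G_x^*$ with $\|G_x\|\le2\eps$ and $\|G_x\eta-F_x\eta\|\le2\eps^2$.

Choose a maximal set of \emph{centers} in $\Lambda$ with mutual distances greater than $r$, and assign each site to a center within distance $r$. The gate of a center $a$ is $\exp(-\sum_xG_x)$, where the sum runs over the at most $(3r)^d$ sites assigned to $a$. It is supported in $B_{9r}(a)$. A ball of radius $18r$ is covered by $36^d$ sets of diameter at most $r$, so it contains at most $m$ centers. A greedy coloring thus arranges the gates into $m$ layers with disjoint balls. This defines $V$.

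Fix $z$ and put $\rho=(18m+10)r$. Let $V_z$ be the circuit that keeps only the gates with center in $B_\rho(z)$, and let $\Lambda_z$ be the set of sites assigned to these centers. Then $V^*Q_zV=V_z^*Q_zV_z$ and
\[
B_{3r}(z)\subset\Lambda_z\subset B_{\rho+r}(z) .
\]
For anti-Hermitian $Y_1,\dots,Y_n$, Taylor's formula for $t\mapsto\prod_je^{tY_j}$ gives
\[
\Big\|\prod_je^{Y_j}-1-\sum_jY_j\Big\|\le\frac12\Big(\sum_j\|Y_j\|\Big)^2 .
\]
We apply this to $V_z$ and replace $G_x\eta$ by $F_x\eta$. The result is
\begin{equation}\label{eq:first}
\|Q_zV\eta\|=\|Q_zV_z\eta\|\le\Big\|Q_z\Big(1-\sum_{x\in\Lambda_z}F_x\Big)\eta\Big\|+Cr^{2d}\eps^2 .
\end{equation}

The operator on the right is a function of the commuting projections $Q_y$. Consider a joint eigenspace on which $Q_z=1$ and $Q_y=0$ for all $y$ with $3r<|y-z|\le\rho+7r$. The sites $x\in B_{\rho+7r}(z)$ with $Q_x=1$ then form a nonempty subset of $B_{3r}(z)$, of diameter at most $6r$. Exactly one $F_x$ with $x\in\Lambda_z$ equals one, namely that of the smallest such site. So the operator vanishes on this eigenspace. On any eigenspace it is bounded by $|\Lambda_z|$. Therefore
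\[
\Big\|Q_z\Big(1-\sum_{x\in\Lambda_z}F_x\Big)\eta\Big\|^2\le|\Lambda_z|^2\sum_{3r<|y-z|\le\rho+7r}\langle Q_zQ_y\rangle_\eta\le Cr^{3d}\eps^4,
\]
because $\langle Q_zQ_y\rangle_\eta\le2\eps^4$ by \eqref{eq:hyp}. Together with \eqref{eq:first} this proves the lemma.
\end{proof}

\subsection{Step 2}
We now iterate. Let $\theta=72m+1$ and $\beta=\log(3/2)/\log\theta$. For $k\ge0$ we set
\begin{equation}\label{def:scales}
\eps_k=\eps^{(3/2)^k},\qquad r_k=\theta^k\lceil10\xi\log(1/\eps)\rceil,\qquad g_k=2(3r_k)^d\eps_k .
\end{equation}

\begin{lemma}\label{lem:iter}
Under the assumptions of Theorem \ref{thm:state}, with $c_0$ small, there are $(r_k,g_k)$-circuits $V_k$ such that $U_k=V_{k-1}\cdots V_0$ converges to a unitary $U$ with $Q_xU\eta=0$ for all $x$. Conjugation by $U_k$ enlarges supports by at most $r_k/4$, and
\begin{equation}\label{eq:gk}
\sum_{j\ge0}g_j\le Cr_0^d\eps,\qquad\sum_{j\ge k}r_j^dg_j\le C\eps_k^{1/2}\le Ce^{-c(r_k/\xi)^\beta} .
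\end{equation}
\end{lemma}

\begin{proof}
We may assume $c_0\le1/e$. Then \eqref{def:scales} gives
\begin{equation}\label{eq:rk}
r_k\le11\xi\,(\log(1/\eps_k))^{1/\beta} .
\end{equation}
The function $t^{1/4}(\log(1/t))^{2d/\beta}$ is bounded on $(0,1)$. For small $c_0$ we thus have
\begin{equation}\label{eq:small}
C_*r_k^{2d}\eps_k^{1/2}\le C\xi^{2d}\eps^{1/4}\le1\qquad\text{for all }k .
\end{equation}
The bounds \eqref{eq:gk} follow from \eqref{def:scales}, \eqref{eq:rk} and \eqref{eq:small}.

Suppose that $V_0,\dots,V_{k-1}$ have been constructed and that $\|Q_xU_k\eta\|\le\eps_k$ for all $x$. This holds for $k=0$ with $U_0=1$. Conjugation by $U_k$ enlarges supports by at most $18m\sum_{j<k}r_j\le r_k/4$. Let $X\subset B_{7r_k}(x)$ and $\dist(X,Y)>r_k$. We apply \eqref{def:clust} for the original state $\eta$ to the enlarged sets and find
\[
\Cor_{U_k\eta}(X,Y)\le(17r_k)^de^{-r_k/(2\xi)}\le(17r_k)^d\eps_k^5\le\eps_k^4,
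\]
where the last inequality uses \eqref{eq:small}. Lemma \ref{lem:step} now gives $V_k$ with
\[
\|Q_xU_{k+1}\eta\|\le C_*r_k^{2d}\eps_k^2\le\eps_{k+1} .
\]
Since $\|V_k-1\|\le|\Lambda|g_k$ is summable, $U_k$ converges, and the limit satisfies $Q_xU\eta=0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:state}]
We run the layers one after another, giving each layer of $V_k$ the time $2^{-k-1}/m$. This generates $U$ in unit time. The terms of radius $9r_k$ have norm at most $m2^{k+1}g_k\le C\eps_k^{1/4}\le Ce^{-c(r_k/\xi)^\beta}$. So $U$ is quasi-local.

Balls are connected by steps of length one. A gate whose ball misses $\partial A$ therefore acts on one side of the cut and does not change the entropy. At most $m|\partial A|$ balls of $V_k$ meet $\partial A$. Lemma \ref{lem:SIE} and \eqref{eq:gk} give
\[
|S_\eta(A)-S_{U\eta}(A)|\le C|\partial A|\log D\sum_kr_k^dg_k\le C\sqrt\eps\,|\partial A|\log D,
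\]
which is \eqref{eq:entdiff}.

The space $\mathcal C$ has a basis of vectors $\prod_x(1-Q_x)\phi$, where $\phi$ is a product vector. Only the factors with $x\in\partial A$ act across the cut, and together they act on at most $3^d|\partial A|$ sites. Each basis vector thus has Schmidt rank at most $D^{3^d|\partial A|}$. Hence $U\eta\in\mathcal C$ has Schmidt rank at most $D^{3^d|\partial A|}\dim\mathcal C$, and \eqref{eq:code} follows.
\end{proof}

\begin{remark}
For the entropy bounds, polynomial clustering is enough. Replace $e^{-\dist(X,Y)/\xi}$ in \eqref{def:clust} by $(\xi/\dist(X,Y))^{34d}$ and take $r_k=\lceil\eps_k^{-1/(8d)}\rceil$. If $\eps$ is small in terms of $d$ and $\xi$, then $r_0\ge2\xi$, $r_{k+1}\ge\theta r_k$, $C_*r_k^{2d}\eps_k^{1/2}\le1$ and $(17r_k)^d(2\xi/r_k)^{34d}\le\eps_k^4$. The same induction then gives \eqref{eq:entdiff} and \eqref{eq:code}.
\end{remark}

\subsection{Step 3}
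We return to the ground state of \eqref{def:H}, and constants may again depend on $q$ and $\gamma$. Let $W$ be the unitary of Proposition \ref{prop:bog}.

\begin{lemma}\label{lem:clust}
The state $W\psi$ is $\xi$-clustering with $\xi=C\log N$.
\end{lemma}

\begin{proof}
Let $O,O'$ have norm at most one and supports $X,Y$ at distance $w\ge1$. Write $X_t$ for the $t$-neighborhood of $X$, so that $|X_t|\le(2t+1)^d|X|$. As in \cite{BHV}, we average $W^*OW$ over conjugation by the unitaries on $X_{w/3}^c$, and $W^*O'W$ over conjugation by the unitaries on $X_{2w/3}$. By \eqref{eq:LR}, each operator changes by at most $CN|X|w^de^{-cw}$. The averages are supported in $X_{w/3}$ and $X_{2w/3}^c$, so \eqref{eq:HK} applies to them. Altogether,
\[
\Cor_{W\psi}(X,Y)\le CN|X|e^{-cw} .
\]
If $\xi$ is a large multiple of $\log N$, this is at most $|X|e^{-w/\xi}$ for all $w\ge\xi$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:kac}(ii)]
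We regard each cell as one site and let $Q_x=1-\prod_{i\in I_x}(1-n_i)$. Since $Q_x\le\cN_x$, Proposition \ref{prop:bog} gives $\|Q_xW\psi\|\le\eps:=CN^{-1/2}$. By Lemma \ref{lem:clust}, the condition $\eps\le c_0\xi^{-8d}$ holds for $N\ge N_0$. Here we use that $c_0$ does not depend on the dimension of a cell. Theorem \ref{thm:state} gives a quasi-local $U$ such that, up to a phase,
\begin{equation}\label{eq:product}
UW\psi=\Omega .
\end{equation}
The unitary $W$ is quasi-local too, as one sees by grouping the terms of $K_s$ according to $x_i$ and $|x_i-x_j|$. Products and inverses of quasi-local unitaries are quasi-local, so (ii) follows.
\end{proof}

\subsection{Step 4}
Lemma \ref{lem:SIE} would now give an area law with a constant of order $N$. To obtain \eqref{eq:arealaw}, we cut the unitaries along the boundary and count excitations.

Let $U$ be the product of circuits from Lemma \ref{lem:iter}, with $\xi=C\log N$ and $\eps=CN^{-1/2}$, so that $r_0\le C(\log N)^2$. We may assume $\partial A\ne\emptyset$. Define $U'$ and $U_k'$ by deleting from $U$ and $U_k$ all gates whose ball meets $\partial A$. Define $K_s'$ by deleting from $K_s$ all terms that couple $A$ to its complement, and let $W'$ be its time-one propagator. Then $U'W'$ factorizes across the cut. Hence $\chi=U'W'\psi$ satisfies $S_\chi(A)=S_\psi(A)$.

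\begin{lemma}\label{lem:cut}
Let $f_x=\langle\cN_x\rangle_\chi$ and $\ell=\dist(x,\partial A)$. Then $f_x\le C(\log N)^{4d}$. If $\ell\ge r_0$, then also $f_x\le CN^3e^{-c(\ell/\xi)^\beta}$.
\end{lemma}

\begin{proof}
An operator $O$ on one cell fails to commute with at most one gate per layer. Hence
\begin{equation}\label{eq:leibniz}
\|[V,O]\|\le2mg\|O\|\qquad\text{for every $(r,g)$-circuit }V .
\end{equation}
We apply this to $O=\cN_x^{1/2}$, and we apply Lemma \ref{lem:moments} to $K_s'$. With \eqref{eq:gk} we obtain
\[
f_x^{1/2}\le\|\cN_x^{1/2}W'\psi\|+CN^{1/2}\sum_jg_j\le C+CN^{1/2}r_0^d\eps\le C(\log N)^{2d} .
\]

Now let $\ell\ge r_0$ and choose $k$ with $r_k\le\ell<\theta r_k$. The operator $O=U_k^*\cN_xU_k$ involves only gates whose balls lie in $B_{\ell/4}(x)$. So it is supported in this ball and equals $U_k'^*\cN_xU_k'$. By \eqref{eq:leibniz} and \eqref{eq:gk}, both $U^*\cN_xU$ and $U'^*\cN_xU'$ differ from $O$ by at most
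\begin{equation}\label{eq:tail}
2mN\sum_{j\ge k}g_j\le CNe^{-c(\ell/\xi)^\beta} .
\end{equation}
Let $O_s$ be the Heisenberg evolution of $O$ under the propagator of $K'$ from time $s$ to time $1$. Duhamel's formula gives
\[
\|W^*OW-W'^*OW'\|\le\int_0^1\|[K_s-K_s',O_s]\|\,ds .
\]
Consider a deleted term on the spins $i,j$, and put $t=\min(|x-x_i|,|x-x_j|)$. A shortest path from $x_i$ to $x_j$ meets $\partial A$, so $t+|x_i-x_j|\ge\ell$. By \eqref{eq:LR} and $\|O\|\le N$, the commutator of this term with $O_s$ has norm at most
\[
CNe^{-c|x_i-x_j|-c(t-\ell/4)_+}\le CNe^{-\frac34c(t+|x_i-x_j|)} .
\]
There are at most $N^2$ terms for each pair of cells, so the sum is at most $CN^3e^{-c\ell}$. Combining this with \eqref{eq:tail}, we find that $f_x$ differs from $\langle\cN_x\rangle_{UW\psi}$ by at most $CN^3e^{-c(\ell/\xi)^\beta}$. The latter expectation vanishes by \eqref{eq:product}.
\end{proof}

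\begin{proof}[Proof of Theorem \ref{thm:kac}(i)]
A spin with $\langle n_i\rangle_\chi=t$ has entropy at most $t\log(eq/t)$. We use subadditivity, concavity of this function within each cell, and $f\log(1/f)\le\sqrt f$. This gives
\[
S_\psi(A)=S_\chi(A)\le\sum_xf_x\log\frac{eqN}{f_x}\le\sum_x\big(f_x\log(eqN)+\sqrt{f_x}\big) .
\]
At most $(2\ell+1)^d|\partial A|$ sites lie within distance $\ell$ of $\partial A$. Let $\ell_0=(\log N)^{2+1/\beta}$. For large $N$ we have $\ell_0\ge r_0$ and $(\ell_0/\xi)^\beta\ge c(\log N)^{1+\beta}$. By the second bound of Lemma \ref{lem:cut}, the sites at distance more than $\ell_0$ then contribute at most $|\partial A|$. By the first bound, the other sites contribute at most $C\ell_0^d(\log N)^{4d+1}|\partial A|$. After increasing $N_0$, we obtain \eqref{eq:arealaw} with $p=d(6+1/\beta)+2$.
\end{proof}

\subsection{Step 5}
It remains to write a large spin as a cell of qubits without closing the gap.

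\begin{proof}[Proof of Corollary \ref{cor:spin}]
Put $N=2\sfs$ qubits in each cell and read $\mathbf S_x$ in \eqref{def:Hs} as their total spin. Let
\[
\widetilde H=H+\frac\kappa\sfs\sum_x\big(\sfs(\sfs+1)-\mathbf S_x^2\big) .
\]
Up to an additive constant and a factor that depends only on $\kappa$, this has the form \eqref{def:H}. Write $\mathcal V_j$ for the representation of spin $j$. The Hilbert space is a direct sum of invariant sectors $\bigotimes_x\mathcal V_{\sfs-k_x}$ with integers $k_x\ge0$. The sector $k=0$ occurs once and carries the original Hamiltonian. In a general sector the added term is at least $\kappa\sum_xk_x$.

Consider the Clebsch--Gordan isometry $\mathcal V_{\sfs-k}\to\mathcal V_\sfs\otimes\mathcal V_k$. By the projection theorem for vector operators, it compresses the spin of the first factor to $\frac{\sfs+1}{\sfs-k+1}$ times the spin of $\mathcal V_{\sfs-k}$. Each component of the compression thus differs from that spin by at most $k$ in norm. We compress the original Hamiltonian with the product of these isometries. The result is bounded below by $E$. Since each term of \eqref{def:Hs} is linear in each of its spins, the result differs from $H$ in the sector $(k_x)$ by at most $C_d\sum_xk_x$. Hence $H\ge E-C_d\sum_xk_x$ in that sector.

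For $\kappa=C_d+\gamma$, the Hamiltonian $\widetilde H$ therefore has the unique ground state $\psi$ and gap at least $\gamma$. The embedding into qubits does not change the entropy of a union of cells, and Theorem \ref{thm:kac} gives the claim.
\end{proof}

\end{document}
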